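\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title[Elliptic Fekete polynomials]{Elliptic Fekete polynomials: bounded potential and optimal condition number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shub and Smale proved in 1993 that a polynomial whose $n$ zeros minimize the logarithmic energy on the Riemann sphere has condition number at most $\sqrt{n(n+1)}$. We prove that the condition number is $O(\sqrt n)$, the smallest order possible for any polynomial.

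We also find the exact growth exponent of the worst condition number among configurations with energy within $c\log n$ of the minimum, the class in Smale's seventh problem. Finally, we show that the Coulomb gas gives optimally conditioned polynomials almost surely when $\beta\gtrsim(\log n)^2$. The proofs combine bounds on Lagrange polynomials with comparisons in which a spherical cap is rotated and sheared.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $S$ be the unit sphere in $\R^3$, identified with $\C\cup\{\infty\}$ by stereographic projection, and let $\sigma$ be its normalized area measure. A configuration $X=\{x_j\}_1^n$ of $n\ge2$ distinct points has \emph{energy} and \emph{excess}
$$H(X)=\sum_{j\ne k}\log\frac1{|x_j-x_k|},\qquad \calE(X)=H(X)-\min_{S^n}H.$$
If $\calE(X)=0$, then $X$ is a \emph{Fekete configuration}, and a polynomial with these zeros is an \emph{elliptic Fekete polynomial}.

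The Shub--Smale condition number of $P(z)=\sum_0^n a_kz^k$, with zeros $z_j$, is
$$\mu=\sqrt n\,\|P\|\,\max_j\frac{(1+|z_j|^2)^{n/2-1}}{|P'(z_j)|},\qquad \|P\|^2=\sum_k\binom nk^{-1}|a_k|^2.$$
It measures how sensitive the zeros are to perturbations of the coefficients. It can be expressed through the moduli of the \emph{weighted Lagrange polynomials},
$$\ell_j(x)=\prod_{k\ne j}\frac{|x-x_k|}{|x_j-x_k|}.$$
Indeed $\|P\|^2=(n+1)\int|P|^2(1+|z|^2)^{-n}d\sigma$, which gives (cf.~\cite{SS,BEMO})
\begin{equation}\label{mu}
\mu(X)=\tfrac12\sqrt{n(n+1)}\,\max_j\big\|\,|\cdot-x_j|\,\ell_j\,\big\|_{L^2(\sigma)}.
\end{equation}
If $X^{j\to y}$ is obtained by moving $x_j$ to $y$, then
\begin{equation}\label{move}
\ell_j(y)^2=e^{H(X)-H(X^{j\to y})}.
\end{equation}
These two formulas yield the inequality of Shub and Smale \cite{SS},
\begin{equation}\label{SS}
\mu(X)\le\sqrt{n(n+1)}\;e^{\calE(X)/2}.
\end{equation}
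It is the motivation for Smale's seventh problem \cite{Sm}, which asks for a polynomial time construction of configurations with $\calE\le c\log n$.

Beltr\'an, Etayo, Marzo and Ortega-Cerd\`a \cite{BEMO} showed that every polynomial has $\mu\gtrsim\sqrt n$. They also constructed special configurations, lying on parallels, with $\mu\lesssim\sqrt n$. This leaves a gap between $\sqrt n$ and $n$ for the Fekete polynomials themselves, and to our knowledge the exponent in \eqref{SS} has not been improved for them. Our first result closes the gap.

\begin{thm}\label{t1} (\emph{``Optimal conditioning''}) There is an absolute constant $C$ such that $\mu(X)\le C\sqrt n$ for every Fekete configuration.
\end{thm}

This follows from a pointwise description of Fekete polynomials.

\begin{thm}\label{t2} (\emph{``Bounded potential''}) For every Fekete configuration and every $y\in S$ we have, with absolute implied constants,
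\begin{equation}\label{two}
\prod_{j=1}^n|y-x_j|\asymp\Big(\frac2{\sqrt e}\Big)^{n}\sqrt n\,\dist(y,X),\qquad\text{and}\qquad \ell_j(y)\asymp\frac{\dist(y,X)}{|y-x_j|}.
\end{equation}
\end{thm}

\begin{rem}
Together with Lemma \ref{temp}(i) below, \eqref{two} gives $\sum_j\ell_j(y)\asymp1+n\dist(y,X)$. So the Lebesgue constant $\max_y\sum_j\ell_j(y)$ of Fekete points has exact order $\sqrt n$, whereas the classical bound is $n$. It also follows that the point energies $-\sum_{k\ne j}\log|x_j-x_k|$ all agree up to $O(1)$.
\end{rem}

Next we determine how well conditioned a solution of Smale's problem has to be. Put
$$\mu_n^*(c)=\sup\{\,\mu(X)\,;\,\calE(X)\le c\log n\,\}.$$
The inequality \eqref{SS} gives $\mu_n^*(c)\lesssim n^{1+c/2}$. (Smale sums over $j<k$, so his constant is half of our $c$.)

\begin{thm}\label{t3} (\emph{``The sharp exponent''}) For every $c>0$,
$$\lim_{n\to\infty}\frac{\log\mu_n^*(c)}{\log n}=
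\begin{cases}\frac12+\sqrt{c/2},& c\le\frac12,\\[2pt] \frac34+\frac c2,& c\ge\frac12.\end{cases}$$
\end{thm}

In particular, Shub and Smale's original target $\mu\le n$ is met for large $n$ by all such configurations when $c<\frac12$, but not when $c>\frac12$.

Our last result concerns the Coulomb gas, that is, a random configuration with law proportional to $e^{-\beta H}d\sigma^{\otimes n}$.

\begin{thm}\label{t4} (\emph{``Low temperatures''}) Let $\beta=\beta_n\ge c\log n$, where $c>0$. There is $C=C(c)$ such that, with probability at least $1-Cn^{-2}$,
$$\mu(X)\le C\sqrt n\,\exp\Big(\frac{C\log n}{\sqrt\beta}\Big).$$
Hence $\mu=n^{1/2+o(1)}$ almost surely. If $\beta_n\ge c(\log n)^2$, then almost surely $\mu\asymp\sqrt n$ and \eqref{two} hold for all large $n$, with constants depending only on $c$.
\end{thm}

The proof of Theorem \ref{t4} adapts the method of Ameur and Romero \cite{AR}, which builds on \cite{A,AOC}. They use the planar form of \eqref{move} and an exact change of variables to show that Lagrange polynomials stay bounded when $\beta\gtrsim\log n$. The geometry of the configuration is then deduced from that bound.

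Here the same bound controls the potential up to a logarithm of the distance. To remove the logarithm, we use moves of many particles. We rotate a cap of radius $M/\sqrt n$ by a random angle, at a cost of about $M^{4/3}$, and then shear it. If the cap carried an average shear stress $\tau$, the shear would gain about $\tau^2M^2$. So the stress decays like a power of $M$, and its effect on the potential is summable over dyadic scales. Related work is discussed in Section \ref{conc}.

\subsection{Plan of this paper}
Section \ref{lag} draws geometric consequences from a bound on the Lagrange polynomials. Section \ref{ker} estimates some double integrals. Section \ref{rot} contains the main step, the decay of the stress. Theorems \ref{t1}, \ref{t2} and \ref{t4} are proved in Section \ref{pot}, and Theorem \ref{t3} in Section \ref{expo}.

\subsection*{Notational conventions}
Throughout, $\eps=n^{-1/2}$ and $D(p,r)=\{x\in S\,;\,|x-p|<r\}$. We write $dA=4\pi\,d\sigma$, and $\Delta$ is the full Laplace--Beltrami operator. Vector fields are tangent to $S$, but are differentiated as maps into $\R^3$. For a measure $\alpha$ we put $\alpha(f)=\int f\,d\alpha$. Implied constants may depend on the parameter $K$ introduced below, and $n$ is assumed large in terms of $K$.

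\section{Lagrange polynomials and their basic properties}\label{lag}

Put $\kappa=\int\log|x-y|\,d\sigma(y)=\log2-\frac12$. To a configuration we attach
$$\nu=\sum_j\delta_{x_j}-n\sigma,\qquad U(y)=\sum_j\log|y-x_j|-n\kappa,\qquad V(y)=U(y)-\log\frac{\dist(y,X)}\eps.$$
Since $\Delta\log|\cdot-y|=-\frac12$ away from $y$, we have $\Delta U\,dA=2\pi\nu$. The function $V$ extends continuously to $S$, and
\begin{equation}\label{lV}
|y-x_j|\,\ell_j(y)=\dist(y,X)\,e^{V(y)-V(x_j)}.
\end{equation}
Thus Theorem \ref{t2} says that $V$ is bounded.

Let $z$ be a stereographic coordinate with $z(p)=0$. Then
\begin{equation}\label{chord}
|x-y|=\frac{2|z(x)-z(y)|}{\sqrt{(1+|z(x)|^2)(1+|z(y)|^2)}},
\end{equation}
so the mean of $\log|\cdot-y|$ over the circle $|z|=r$ equals
\begin{equation}\label{jensen}
\log|p-y|+\log^+\frac r{|z(y)|}-\tfrac12\log(1+r^2).
\end{equation}

Fix a smooth $\phi\ge0$ supported in $(-1,1)$ with $\phi(0)>0$. For $\eps\le\delta\le1$, let $\sigma_p$ be the probability measure proportional to $\phi(|x-p|^2/\delta^2)\,d\sigma(x)$, and set
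$$f_p(x)=\int\log|x-y|\,d\sigma_p(y),\qquad U^\delta(p)=\sigma_p(U)=\nu(f_p).$$
With $d_p(x)=\delta+|x-p|$ we have
\begin{equation}\label{fp}
f_p=\log d_p+O(1),\qquad |\nabla^if_p|\lesssim d_p^{-i}\quad(i=1,2,3).
\end{equation}
When $\delta=\eps$, \eqref{jensen} gives, for every configuration and with an absolute constant,
\begin{equation}\label{sub}
U(p)\le U^\eps(p)+C,\qquad \log\ell_j(p)\le\sigma_p(\log\ell_j)+C.
\end{equation}

We say that $X$ is \emph{$K$-tempered} if
$$\ell_j(y)\le(2+|y-x_j|/\eps)^K\qquad\text{for all $j$ and all }y\in S.$$
By \eqref{move}, Fekete configurations are $0$-tempered.

\begin{lem}\label{temp} If $X$ is $K$-tempered, then for $j\ne k$ and $y,y'\in S$:
\begin{enumerate}[label=(\roman*)]
\item $|x_j-x_k|\gtrsim\eps$ and $\dist(y,X)\lesssim\eps$;
\item $|V(y)-V(y')|\lesssim\log(2+|y-y'|/\eps)$;
\item $|\nabla U(y)|\lesssim1/\dist(y,X)$.
\end{enumerate}
\end{lem}

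\begin{proof}
Average $\log\ell_j$ over the circle $|z|=\eps$ about $x_j$. By \eqref{jensen},
$$\sum_{k\ne j}\log^+\frac\eps{|z(x_k)|}\le K\log4+\tfrac12.$$
Hence $|x_j-x_k|\ge3s_0\eps$ with $s_0=s_0(K)>0$. This holds for all $n\ge2$.

Fix $R>0$. On $D(x_j,2R\eps)$ the function $\log\ell_j$ is bounded above, and its mean is bounded below by \eqref{jensen}. So the mean of $|\log\ell_j|$ is bounded. Subtract the boundedly many terms $\log(|\cdot-x_k|/\eps)$ with $k\ne j$ and $x_k$ in this cap. The remainder has bounded mean modulus and constant Laplacian $O(\eps^{-2})$. Interior estimates give
\begin{equation}\label{loc}
|\log\ell_j(y)|+\eps|\nabla\log\ell_j(y)|\le C(K,R)\quad\text{if}\quad\dist(y,X)=|y-x_j|\le R\eps.
\end{equation}

Now let $p\in\Omega=S\setminus\bigcup_jD(x_j,s_0\eps)$. The function $U-\frac n2\log|\cdot+p|$ is $+\infty$ at $-p$ and has Laplacian $-n/4$ elsewhere in $\Omega$. So its minimum over $\Omega$ is attained at a point $y$ with $|y-x_j|=s_0\eps$ for some $j$. Since $|y+p|^2=4-|y-p|^2$, we get
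$$\frac n{16}|y-p|^2\le U(p)-U(y)=\log\frac{\ell_j(p)\,|p-x_j|}{\ell_j(y)\,s_0\eps}\lesssim\log(2+|y-p|/\eps).$$
Therefore $|y-p|\lesssim\eps$, which completes (i).

It follows that \eqref{loc} applies to every $y$ and its nearest point $x_j$. This proves (iii), and by \eqref{lV} it shows that $V(y)=V(x_j)+O(1)$. Finally, for any $j,k$, apply \eqref{lV} at a point $y$ with $|y-x_k|=s_0\eps$. This gives $V(x_k)-V(x_j)\lesssim\log(2+|x_j-x_k|/\eps)$, and (ii) follows by symmetry.
\end{proof}

\section{Further preliminaries: Double integrals}\label{ker}

In this section and the next, $X$ is $K$-tempered.

\subsection{Kernels}
Our kernels are symmetric and have specified values on the diagonal. We write $m[\alpha,\alpha']=\iint m\,d\alpha\,d\alpha'$. The two basic examples are
\begin{align*}
g(x,y)&=\log\frac\eps{|x-y|},& g(x,x)&=0,\\
a_v(x,y)&=-\frac{(x-y)\cdot(v(x)-v(y))}{|x-y|^2},& a_v(x,x)&=-\tfrac12\dv v(x),
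\end{align*}
where $v$ is a vector field. Off the diagonal, $a_v$ is the derivative of $g$ along $v$.

We call $m$ \emph{standard} on a cap if, for $x,y$ in the cap, $|m|\lesssim1$ and
$$|\nabla_x^i\nabla_y^jm(x,y)|\lesssim|x-y|^{-i-j},\qquad x\ne y,\quad 0\le i,j\le2.$$
Suppose that a map $F$ satisfies $|\nabla F|\lesssim1$ and $|\nabla^2F|\lesssim1/\rho$ on a cap of radius $O(\rho)$. On that cap,
\begin{equation}\label{diff}
|\nabla_x^i\nabla_y^j(F(x)-F(y))|\lesssim|x-y|^{1-i-j},\qquad 0\le i,j\le2.
\end{equation}
In particular $a_v$ is standard there if $v$ satisfies these two bounds.

\subsection{Localized charges}
Let $D=D(p,\rho)$ with $\eps\le\rho\le4$, and put $L=\rho/\eps$ and $\lambda=\log(2+L)$. Take a cutoff $\zeta$ which is radial about $p$, equals $1$ on $D(p,3\rho)$, is supported in $D(p,4\rho)$, and has $|\nabla^i\zeta|\lesssim\rho^{-i}$. Define
$$u=\zeta\cdot(U-V(p)),\qquad \nu_D=\tfrac1{2\pi}\Delta u\,dA.$$
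Then $\nu_D=\nu$ on $D(p,3\rho)$. By Lemma \ref{temp}, every cap $Q$ of radius $\eps$ satisfies
\begin{equation}\label{unit}
\int_Q|u|\,dA\lesssim\lambda\eps^2,\qquad|\nu_D|(Q)\lesssim\lambda.
\end{equation}
The measure $\nu-\nu_D$ is the Laplacian of a function vanishing on $D(p,3\rho)$. Hence
\begin{equation}\label{harm}
\nu(F)=\nu_D(F)\quad\text{if $F$ is harmonic outside }\overline{D(p,2\rho)}.
\end{equation}

We also need a sharper cutoff. Let $q\in S$ and $M\ge4$, with $r=M\eps\le\frac14$. Choose $\chi=\chi_{q,M}$ radial about $q$, with the same profile for all $q$, such that
$$0\le\chi\le1,\qquad \operatorname{supp}\chi\subset D(q,r),\qquad\chi=1\text{ on }D(q,r-M^{1/3}\eps),$$
and $|\nabla^i\chi|\lesssim(M^{1/3}\eps)^{-i}$. The annulus $\Sigma$ between the two caps has area $\lesssim M^{4/3}\eps^2$.

\begin{lem}\label{seam} Suppose that $m$ is standard on $D(p,4\rho)$. Then
\begin{enumerate}[label=(\alph*)]
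\item $|m[\nu_D,\nu_D]|\lesssim L^2\lambda^2$.
\end{enumerate}
If $r\le\rho$, then also
\begin{enumerate}[label=(\alph*),start=2]
\item $|m[\chi\nu_D,\chi\nu_D]|\lesssim M^2\lambda^3$,
\item $|m[\chi\nu_D,(1-\chi)\nu_D]|\lesssim M^{4/3}\lambda^3$.
\end{enumerate}
In (b) it is enough that $m$ be standard on $D(q,r)$. If $D=D(q,r)$, then in (c) one may also take $m=g$, and for either kind of kernel one may replace the first $\nu_D$ by its average under rotations about $q$.
\end{lem}

\begin{proof}
In this proof we measure lengths in units of $\eps$. With a smooth cutoff, write $m=m_0+m_1$, where $m_0$ vanishes for $|x-y|\ge1$ and $m_1$ vanishes for $|x-y|\le\frac12$. The bounds \eqref{unit} are preserved by averaging under rotations.

For standard $m$, \eqref{unit} shows that $m_0$ contributes $O(L^2\lambda^2)$ to (a) and $O(M^2\lambda^2)$ to (b). It contributes $O(M^{4/3}\lambda^2)$ to (c), since there both variables are within distance $1$ of $\Sigma$.

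For $m=g$ and $D=D(q,r)$, we have $\nu_D=\nu$ near $\Sigma$, and $\int|m_0(x,y)|\,d|\nu|(x)\lesssim1$ by separation. This bound persists after averaging $\nu$ under rotations. Indeed, the atoms become unit masses on circles of radius $\asymp M$. Only $O(M)$ of these circles pass within distance $1$ of $y$, and each contributes $O(1/M)$. So $m_0$ contributes $O(M^{4/3})$.

Let $\psi=\chi$ in (b) and $\psi=1-\chi$ in (c). The contribution of $m_1$ is
$$\frac1{4\pi^2}\iint u(x)u(y)\,\Delta_x\Delta_y\big[\chi(x)\psi(y)m_1(x,y)\big]\,dA(x)\,dA(y),$$
with the first $u$ averaged if necessary. The differentiated factor is dominated by the sum, over $0\le i,j\le2$, of
$$|\nabla^i\chi(x)|\,|\nabla^j\psi(y)|\,(1+|x-y|)^{i+j-4},$$
with an extra factor $\lambda$ if $m=g$ and $i=j=2$. Bound each derivative of a cutoff by its supremum on its support. By \eqref{unit} we may then replace each $|u|$ by $C\lambda$, after enlarging the supports by one unit. The remaining integrals are as follows.
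\begin{itemize}
\item For $i=j=0$ we get $O(M^2)$ in (b). In (c) we get at most a constant times $\int_{D(q,r)}(1+\dist(x,\Sigma))^{-2}\,dA\lesssim M^{4/3}$.
\item For $i+j\in\{1,2\}$, one variable lies in $\Sigma$ and the integral in the other is $O(\lambda)$. We get $O(M^{4/3}\lambda)$.
\item For $i+j=3$, both variables lie in $\Sigma$. We get $O(M^{-1}\cdot M^{4/3}\cdot M)$.
\item For $i+j=4$ we get $O(M^{-4/3}\cdot M^{8/3}\cdot\lambda)$.
\end{itemize}
This proves (b) and (c). In (a) only the term $(1+|x-y|)^{-4}$ occurs, and its integral is $O(L^2)$.
\end{proof}

\section{Rotation and shear}\label{rot}

\subsection{The moves}
Fix $q$, $M$, $r=M\eps$ and $\chi$ as above. Let $e_1,e_2$ be an orthonormal basis of $q^\perp$, chosen measurably in $q$. Let $\eta$ be a radial cutoff at scale $r$, equal to $1$ on $D(q,r)$ and supported in $D(q,2r)$. The two \emph{shear fields} are
$$w=x\times\nabla(\eta P),\qquad P=(x\cdot e_1)(x\cdot e_2)\quad\text{or}\quad P=(x\cdot e_1)^2-(x\cdot e_2)^2.$$
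They are divergence free, satisfy $|\nabla^iw|\lesssim r^{1-i}$, and average to zero under rotations about $q$. Let $\Psi_t$ be the flow of $w$. It preserves $\sigma$.

Let $R_\theta$ be the rotation about $q$ by a uniformly random angle $\theta$. Let $\xi_1,\dots,\xi_n$ be uniform on $[0,1]$, with all these variables independent. Define a random configuration $X^*$ by
$$x_j^*=R_\theta x_j\ \text{ if }\chi(x_j)>\xi_j,\qquad x_j^*=x_j\ \text{ otherwise}.$$
Expectation over $\theta$ and $\xi$ is denoted by $\mathbb E$.

With two choices of $w$ and with $t=\pm M^{-1/3}$, there are eight numbers
$$H(X)-H(\Psi_tX),\qquad H(X)-\mathbb EH(\Psi_tX^*).$$
The \emph{gain} $G(q,M)$ is the maximum of these numbers and $0$. Let $\calG(X)$ be the supremum of the mean values of $G(\cdot,M)$ over caps of radius at least $\eps$, where $M=4,8,16,\dots$ and $M\eps\le\frac14$. No move can gain more than the excess, so
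\begin{equation}\label{GE}
\calG(X)\le\calE(X).
\end{equation}

\begin{lem}\label{shear} For each shear field,
$$|a_w[\chi\nu,\chi\nu]|\lesssim M^{5/3}\log^3M+M^{1/3}G(q,M).$$
\end{lem}

\begin{proof}
We use Lemma \ref{seam} with $D=D(q,r)$, so that $\lambda\asymp\log M$.

\smallskip
\noindent\emph{Step 1. (Shearing).} Put $k(x,y)=g(\Psi_tx,\Psi_ty)$ and write
$$k=g+ta_w+t^2b_t.$$
For $|t|\le1$, the maps $\Psi_t$, $\partial_t\Psi_t$ and $\partial_t^2\Psi_t$ satisfy \eqref{diff} on $D(q,4r)$, and $|\Psi_tx-\Psi_ty|\asymp|x-y|$. The kernels $\partial_tk$ and $\partial_t^2k$ are homogeneous of degree zero in the differences of these maps. So $a_w$ and $b_t$ are standard on $D(q,4r)$. For each $x$, the functions $a_w(x,\cdot)$ and $b_t(x,\cdot)$ are harmonic outside $\overline{D(q,2r)}$, because $\Delta_yg$ is constant off the diagonal.

Since $\int k(x,y)\,d\sigma(y)=\log\eps-\kappa$, a measure $\alpha$ of mass zero satisfies
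\begin{equation}\label{neutral}
k[n\sigma+\alpha,n\sigma+\alpha]=k[\alpha,\alpha]+n^2(\log\eps-\kappa).
\end{equation}
Thus $H(\Psi_tX)-H(X)=(k-g)[\nu,\nu]$. Take $t=\pm M^{-1/3}$. By \eqref{harm} and Lemma \ref{seam}(a),
\begin{equation}\label{e1}
H(\Psi_tX)-H(X)=t\,a_w[\nu,\nu]+O(M^{4/3}\lambda^3).
\end{equation}

\smallskip
\noindent\emph{Step 2. (Rotating first).} Given $\theta$, the points $x_j^*$ are independent. The sum of their laws is $n\sigma+\nu^\theta$, where
$$\nu^\theta=(R_\theta)_*(\chi\nu)+(1-\chi)\nu.$$
Removing the terms with equal indices and using \eqref{neutral}, we obtain
\begin{align*}
\mathbb EH(\Psi_tX^*)-H(\Psi_tX)={}&\mathbb E\,k[\nu^\theta,\nu^\theta]-k[\nu,\nu]\\
&-2\sum_j\chi(x_j)(1-\chi(x_j))\,\mathbb E\,k(R_\theta x_j,x_j).
\end{align*}
The last sum has $O(M^{4/3})$ non-zero terms, each of size $O(\lambda)$.

Let a bar denote the average under rotations about $q$, acting on both variables in the case of a kernel. Then
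$$\mathbb E\,k[\nu^\theta,\nu^\theta]-k[\nu,\nu]=(\bar k-k)[\chi\nu,\chi\nu]+2k[\chi(\bar\nu-\nu),(1-\chi)\nu].$$
The measure $\chi(\bar\nu-\nu)$ has mass zero, so its $k$-potential is harmonic outside $\overline{D(q,2r)}$. As in \eqref{harm}, this potential is annihilated by $\nu-\nu_D$. We may therefore replace $\nu$ by $\nu_D$ in the last term, which is then $O(M^{4/3}\lambda^3)$ by Lemma \ref{seam}(c).

In the first term, $\bar g=g$, and $\bar a_w=0$ because $w$ averages to zero. So $\bar k-k=-ta_w+t^2(\bar b_t-b_t)$. Lemma \ref{seam}(b) and \eqref{e1} now give
\begin{equation}\label{e2}
\mathbb EH(\Psi_tX^*)-H(X)=t\big(a_w[\nu,\nu]-a_w[\chi\nu,\chi\nu]\big)+O(M^{4/3}\lambda^3).
\end{equation}

The left sides of \eqref{e1} and \eqref{e2} are at least $-G(q,M)$ for both signs of $t$. So both coefficients of $t$ are $O(M^{5/3}\lambda^3+M^{1/3}G(q,M))$. Subtracting them proves the lemma.
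\end{proof}

\subsection{General vector fields}
The next result improves the bound of Lemma \ref{seam}(a) by a power of $L$.

\begin{prop}\label{stress} Let $v$ be a smooth vector field supported in $D=D(p,\rho)$, where $\eps\le\rho\le4$. Suppose that $|\nabla^iv|\le\rho^{1-i}$ for $i=0,1,2$. Then
$$|a_v[\nu,\nu]|\lesssim L^{7/4}\lambda^3+L^{3/4}\calG(X).$$
\end{prop}

\begin{proof}
The kernel $a_v$ is standard on $D(p,4\rho)$, and $a_v(x,\cdot)$ is harmonic off the support of $v$. So $a_v[\nu,\nu]=a_v[\nu_D,\nu_D]$ by \eqref{harm}. If $L<8$, we apply Lemma \ref{seam}(a).

Otherwise choose a power of two $M$ with $4\le M\le L^{3/4}<2M$. Then $r=M\eps\le\min\{\rho,\frac14\}$. The integral $\int\chi_{q,M}(x)\,d\sigma(q)$ is independent of $x$ and comparable to $r^2$. Hence
\begin{equation}\label{avg}
|a_v[\nu_D,\nu_D]|\lesssim\frac1{r^2}\int_{D(p,5\rho)}\big|a_v[\chi_{q,M}\nu_D,\nu_D]\big|\,d\sigma(q).
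\end{equation}
Fix $q$. By Lemma \ref{seam}(c),
$$a_v[\chi\nu_D,\nu_D]=a_v[\chi\nu_D,\chi\nu_D]+O(M^{4/3}\lambda^3).$$
The first term on the right vanishes unless $D(q,r)$ meets $D$. In that case $\chi\nu_D=\chi\nu$.

Let $w_1,w_2$ be the shear fields at $q$. With bounded coefficients $e\in\R^3$ and $c_i\in\R$ we can write
$$v=v_0+c_1w_1+c_2w_2+v',\qquad v_0=e\times x+c_0\nabla(q\cdot x),$$
where $v'$ and $\nabla v'$ vanish at $q$. Indeed, $v_0$ can match the value, curl and divergence of $v$ at $q$. The shear fields vanish at $q$, and their derivatives there span the symmetric matrices of trace zero.

On $D(q,r)$ the second derivatives of $v_0,w_1,w_2$ are bounded. So $|\nabla^2v'|\lesssim1/\rho$ and $|\nabla v'|\lesssim r/\rho$ there. Thus $(\rho/r)a_{v'}$ is standard on $D(q,r)$, and Lemma \ref{seam}(b) gives
$$|a_{v'}[\chi\nu,\chi\nu]|\lesssim(M/L)M^2\lambda^3\lesssim M^{5/3}\lambda^3.$$

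A direct computation shows that $a_{v_0}(x,y)=\frac{c_0}2(q\cdot x+q\cdot y)$, also on the diagonal. Therefore
$$a_{v_0}[\chi\nu,\chi\nu]=c_0\,\nu(\chi)\,\nu(\chi\,q\cdot x).$$
Move the Laplacian in $\nu_D$ onto the test function and use \eqref{unit}. Each of the two factors is then $O(M^{2/3}\lambda)$.

Lemma \ref{shear} handles $w_1$ and $w_2$. Altogether, the integrand in \eqref{avg} is
$O(M^{5/3}\lambda^3+M^{1/3}G(q,M))$. Hence
$$|a_v[\nu,\nu]|\lesssim\frac{L^2}{M^2}\big(M^{5/3}\lambda^3+M^{1/3}\calG(X)\big).$$
Since $M\asymp L^{3/4}$, this is the claim.
\end{proof}

\section{The potential}\label{pot}

\subsection{Fekete configurations}
For a vector field $v$, let $\dot H(v)=\sum_{j\ne k}a_v(x_j,x_k)$ be the derivative of the energy along $v$. Given $\delta\in[\eps,1]$, put $v_p=\frac2n\nabla f_p$.

\begin{prop}\label{main} If $X$ is $K$-tempered, then for every $p\in S$,
$$|\dot H(v_p)-2U^\delta(p)|\lesssim1+\frac\eps\delta\,\calG(X).$$
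\end{prop}

\begin{proof}
For smooth $f$, integration by parts gives
$$\int a_{\nabla f}(x,y)\,d\sigma(y)=\int\nabla f(y)\cdot\nabla_yg(x,y)\,d\sigma(y)=\tfrac12(f(x)-\sigma(f)).$$
Expanding $\sum_j\delta_{x_j}=\nu+n\sigma$ and removing the diagonal, we get
$$\dot H(v_p)=2U^\delta(p)+a_{v_p}[\nu,\nu]+\tfrac12\sum_j\dv v_p(x_j).$$
Since $\dv v_p=\frac1n(d\sigma_p/d\sigma-1)$, the last sum is $O(1)$ by separation.

By \eqref{fp}, $|\nabla^iv_p|\lesssim\eps^2d_p^{-1-i}$. Use a dyadic partition of unity about $p$ to split $v_p$ into pieces supported in $D(p,\rho)$, where $\rho=\delta,2\delta,4\delta,\dots\le4$. The piece at scale $\rho=L\eps$ is $CL^{-2}$ times a field as in Proposition \ref{stress}. Hence
$$|a_{v_p}[\nu,\nu]|\lesssim\sum_{L=2^i\delta/\eps}\big(L^{-1/4}\log^3(2+L)+L^{-5/4}\calG(X)\big)\lesssim1+\frac\eps\delta\,\calG(X).\qedhere$$
\end{proof}

Lemma \ref{temp} also shows that, for tempered configurations,
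\begin{equation}\label{UV}
U^\delta(p)=V(p)+O(\log(2+\delta/\eps)).
\end{equation}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
A Fekete configuration is $0$-tempered, and it has $\calG=0$ and $\dot H=0$. Take $\delta=\eps$. Proposition \ref{main} and \eqref{UV} give $\|V\|_\infty\le C$ for large $n$. For bounded $n$ the same bound follows from separation. With \eqref{lV}, this proves Theorem \ref{t2}.

By \eqref{mu}, \eqref{lV} and Lemma \ref{temp}(i), every tempered configuration satisfies
\begin{equation}\label{muV}
\mu(X)\lesssim\sqrt n\,e^{2\|V\|_\infty}.
\end{equation}
This proves Theorem \ref{t1}.
\end{proof}

\subsection{A complex family of deformations}
Away from minimizers we must estimate $\dot H$. We do so by making the time parameter complex. Let $f$ be one of the functions
$$f_p\qquad\text{or}\qquad\int f_q\,d\omega(q)-f_p,$$
where $\omega$ is a probability measure. Up to a constant, $f=\int\log|\cdot-y|\,d\tau(y)$, with $\tau=\sigma_p-\sigma$ or $\tau=\int\sigma_q\,d\omega(q)-\sigma_p$ respectively. Write $I(\tau)=-\iint\log|x-y|\,d\tau\,d\tau$. Then
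$$I(\tau)=2\int|\nabla f|^2\,d\sigma\lesssim\log n.$$

Put $v=\frac2n\nabla f$. Regard the tangent plane at $x$ as a complex line, with $i$ acting as $x\times\cdot$. For $t\in\C$ define
$$\Phi_t(x)=\frac{(4-|tv(x)|^2)\,x+4\,tv(x)}{4+|tv(x)|^2}.$$
This is inverse stereographic projection applied to $tv(x)$. So $t\mapsto\Phi_t(x)$ is a holomorphic map into $S$, and $\Phi_t(x)=x+tv(x)+O(|tv(x)|^2)$.

\begin{lem}\label{line} Let $X$ be $K$-tempered, and put $B=n\sum_j|v(x_j)|^2$. Then $B=2I(\tau)+O(1)$. There is $c_0=c_0(K)>0$ such that $h(t)=H(\Phi_tX)$ is smooth for $|t|\le c_0\delta/\eps$, and $\Delta_th=B+O(1)$ there.
\end{lem}

\begin{proof}
We have $B=2I(\tau)+\frac4n\nu(|\nabla f|^2)$. Integration by parts, \eqref{fp} and Lemma \ref{temp} give
$$|\nu(|\nabla f|^2)|\lesssim\sup_q\int|\nabla U|\,d_q^{-3}\,dA\lesssim\frac1{\eps\delta}\le n.$$
This proves the first statement.

Since $|v|\lesssim\eps^2/\delta$, no points collide for $|t|\le c_0\delta/\eps$. The speed of $t\mapsto\Phi_t(x_j)$ is $s_j=|v(x_j)|(1+|tv(x_j)|^2/4)^{-1}$. By \eqref{chord},
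$$\Delta_t\log|\Phi_tx_j-\Phi_tx_k|=-\tfrac12(s_j^2+s_k^2).$$
Hence $\Delta_th=(n-1)\sum_js_j^2=(1+O(1/n))B$.
\end{proof}

\subsection{The Coulomb gas}
\begin{proof}[Proof of Theorem \ref{t4}]
Let $\mathbf E$ denote expectation for the gas, and take $\delta=\eps$. Each step below discards an event of probability at most $n^{-2}$.

\smallskip
\noindent\emph{Step 1. (Lagrange polynomials).} This step is the argument of \cite{AR}. By \eqref{move} and Fubini's theorem, $\mathbf E\int\ell_j^{2\beta}d\sigma=1$. By Markov's inequality we may assume that $\sum_j\int\ell_j^{2\beta}d\sigma\le n^3$. Then \eqref{sub} and Jensen's inequality give
$$\ell_j\le C(Cn^4)^{1/(2\beta)}.$$
So $X$ is $K$-tempered with $K=K(c)$.

\smallskip
\noindent\emph{Step 2. (The gain).} For fixed $\theta$ and $\xi_j$, the map $x_j\mapsto x_j^*$ rotates a rotation invariant set and fixes its complement. So each move $X\mapsto X'$ in Section \ref{rot} is a bijection preserving $\sigma^{\otimes n}$, and
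$$\mathbf E\,e^{\beta(H(X)-H(X'))}=1.$$
Jensen's inequality gives $\mathbf E\,e^{\beta G(q,M)}\le9$. We may thus assume that $\sum_M\int e^{\beta G(q,M)}d\sigma(q)\le n^3$. A cap of radius at least $\eps$ has measure at least $1/(4n)$. Another use of Jensen's inequality gives
$$\calG(X)\le\beta^{-1}\log(4n^4)\lesssim1.$$

\smallskip
\noindent\emph{Step 3. (The derivative).} Let $p$ run through an $\eps$-net with $O(n)$ points. Take $f=f_p$ and $|t|=T=\beta^{-1/2}$. The derivative of $\Phi_t-\mathrm{id}$ is $O(T\eps^2d_p^{-2})$. So for large $n$, $\Phi_t$ is a diffeomorphism with Jacobian $J_t\ge\exp(-C\eps^2d_p^{-2})$. For tempered $X$, separation gives $\prod_jJ_t(x_j)\ge n^{-C}$. A change of variables shows that
$$\mathbf E\Big[e^{\beta(h(0)-h(t))}\prod_jJ_t(x_j)\Big]=1.$$

Write $\langle\cdot\rangle$ for the mean over $|t|=T$. We may assume that $\langle e^{\beta(h(0)-h)}\rangle\le n^{C}$ for every $p$ in the net. Then $\langle(h(0)-h)^+\rangle\lesssim\beta^{-1}\log n$. Lemma \ref{line} gives $|\Delta_th|\lesssim\log n$, so that $\langle h-h(0)\rangle\lesssim T^2\log n$. Hence $\langle|h-h(0)|\rangle\lesssim T^2\log n$. By the Poisson--Green formula,
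$$|\dot H(v_p)|\le|\nabla h(0)|\lesssim T^{-1}\langle|h-h(0)|\rangle+T\sup|\Delta_th|\lesssim\frac{\log n}{\sqrt\beta}.$$

Proposition \ref{main}, \eqref{UV} and Lemma \ref{temp}(ii) now give $\|V\|_\infty\lesssim1+\beta^{-1/2}\log n$. The theorem follows from \eqref{lV}, \eqref{muV} and the Borel--Cantelli lemma, together with the general lower bound $\mu\gtrsim\sqrt n$ of \cite{BEMO}.
\end{proof}

\section{The sharp exponent}\label{expo}

We now prove Theorem \ref{t3}. Take $\delta=\eps\log n$, so that the radius of the disc in Lemma \ref{line} tends to infinity.

\begin{lem}\label{quad} Let $X$ be $K$-tempered with $\calE(X)\le c\log n$, and let $f,\tau,\Phi_t$ be as above. Then, uniformly as $n\to\infty$,
$$|\nu(f)|\le\sqrt{\calE(X)I(\tau)}+o(\log n).$$
If $X$ is a Fekete configuration, then $\calE(\Phi_tX)\le|t|^2I(\tau)+o(\log n)$ for $|t|\le1$.
\end{lem}

\begin{proof}
It suffices to argue along subsequences. Put $h_n(t)=\calE(\Phi_tX)/\log n\ge0$. By Lemma \ref{line} we may assume that $\Delta h_n\to b=\lim2I(\tau)/\log n$ uniformly. On any fixed disc, subtract the Green potential of $\Delta h_n$ and apply Harnack's inequality. Since $h_n(0)\le c$, a subsequence converges in $C^1_{\rm loc}(\C)$ to a function $h\ge0$ with $\Delta h=b$.

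The harmonic function $h-b|t|^2/4$ has a quadratic lower bound. By Liouville's theorem, $h$ is a polynomial of degree at most two. Its Hessian is positive semidefinite with trace $b$, so
$$0\le h(t)\le h(0)+\nabla h(0)\cdot t+\tfrac b2|t|^2,\qquad|\nabla h(0)|^2\le2b\,h(0).$$
By Proposition \ref{main}, \eqref{GE} and linearity, $\dot H(v)=2\nu(f)+O(1)$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
\mbox{}

\noindent\emph{Step 1. (Reduction to a tempered configuration).} Let $\calE(X)\le c\log n$, and let $j$ attain the maximum in \eqref{mu}. Put $p=x_j$, and let $s\ge0$ be the maximum of $\log\ell_j$ on $\overline{D(p,\eps)}$.

The function $\log(|\cdot-p|\,\ell_j)-U$ is constant. Averaging at scale $\eps$ about $p$ shows that this constant is at most $\log\eps+s-U^\eps(p)$. By \eqref{mu} and \eqref{sub},
\begin{equation}\label{red}
\log\mu(X)\le\tfrac12\log n+s+\log\|e^{U^\eps}\|_{L^2(\sigma)}-U^\eps(p)+C.
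\end{equation}

Move $x_j$ to the point where the maximum $s$ is attained. This lowers $H$ by $2s$, and changes $U^\eps$ by $O(1)$.

Now fix a large $K$. As long as the configuration is not $K$-tempered, move some $x_k$ to a point $y$ at which the bound on $\ell_k$ fails. Such a move lowers $H$ by more than $2K\log(2+|y-x_k|/\eps)$. By \eqref{fp} it changes $U^\eps$ by at most $C\log(2+|y-x_k|/\eps)$, where $C$ is absolute. So the process stops at a $K$-tempered configuration $X'$ with
$$\calE(X')\le c\log n-2s,$$
and the total change in $U^\eps$ is at most $C+CcK^{-1}\log n$.

Let $W$ be the function $U^\delta$ associated with $X'$. By \eqref{UV} and \eqref{red},
\begin{equation}\label{red2}
\log\mu(X)\le\Big(\frac12+\frac{Cc}K+o(1)\Big)\log n+s+\log\|e^W\|_{L^2(\sigma)}-W(p).
\end{equation}

\smallskip
\noindent\emph{Step 2. (Upper bound).} Let $\omega$ be the probability measure proportional to $e^{2W}\sigma$, and put $\Ent=\int\log(d\omega/d\sigma)\,d\omega\ge0$. Take $f=\int f_q\,d\omega(q)-f_p$, and let $\nu'$ be the measure $\nu$ associated with $X'$. Then
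$$\log\|e^W\|_{L^2(\sigma)}-W(p)=\omega(W)-W(p)-\tfrac12\Ent=\nu'(f)-\tfrac12\Ent.$$
By \eqref{fp} and Jensen's inequality, for all $y$,
$$-\int f_q(y)\,d\omega(q)\le\int\log\frac1{|y-q|}\,d\omega(q)+C\le\Ent+\log\int\frac{d\sigma(q)}{|y-q|}+C.$$
So $I(\int\sigma_q\,d\omega)\le\Ent+C$. Also $I(\sigma_p)\le\frac12\log n+C$, and the cross term in $I(\tau)$ is at most $2\log2$. Therefore
$$I(\tau)\le\tfrac12\log n+\Ent+C.$$

For any fixed $\gamma\in(0,1]$, Lemma \ref{quad} now gives
$$\nu'(f)\le\frac{c\log n-2s}{2\gamma}+\frac\gamma2\Big(\frac12\log n+\Ent\Big)+o(\log n).$$
Insert this in \eqref{red2}. The resulting coefficients of $s$ and $\Ent$ are non-positive. Letting $n\to\infty$ and then $K\to\infty$, we obtain
$$\limsup_{n\to\infty}\frac{\log\mu_n^*(c)}{\log n}\le\frac12+\frac c{2\gamma}+\frac\gamma4.$$
The choice $\gamma=\min\{1,\sqrt{2c}\}$ gives the required upper bound.

\smallskip
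\noindent\emph{Step 3. (Lower bound).} Fix $\gamma\in(0,1]$ and $s>0$ with $\gamma^2/2+2s<c$. Let $X$ be a Fekete configuration, put $p=x_1$, and let $x_2$ be a nearest neighbour of $p$. Then $|x_2-p|\asymp\eps$.

Take $f=f_p$ and $\Phi=\Phi_{-\gamma}$. This map fixes $p$ and draws the other points towards it. Since $I(\sigma_p-\sigma)=\log(1/\delta)+O(1)$, Lemmas \ref{line} and \ref{quad} give
$$B=(1+o(1))\log n,\qquad\calE(\Phi X)\le(\tfrac12\gamma^2+o(1))\log n.$$

Let $F(y)=\sum_{k\ge3}\log|y-\Phi x_k|$. We claim that, for $y$ within distance $o(\eps)$ of $x_1$ or $x_2$,
\begin{equation}\label{F}
F(y)=n\kappa+\log n-\tfrac12\gamma B+O(1).
\end{equation}
Theorem \ref{t2} gives $\sum_{k\ge3}\log|y-x_k|=n\kappa+\log n+O(1)$. Moreover $\sum_kv(x_k)\cdot\nabla f_p(x_k)=B/2$, and the terms $k=1,2$ in this sum are bounded. It remains to show that the errors
$$\log\frac{|y-\Phi x_k|}{|y-x_k|}+\gamma\,v(x_k)\cdot\nabla f_p(x_k),\qquad k\ge3,$$
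have bounded sum.

Put $d=|x_k-p|$, so that $|y-x_k|\asymp d$. If $d\le2\delta$, then $|v(x_k)|\lesssim\eps^2d/\delta^2$. There are $O(\delta^2/\eps^2)$ such terms, each of size $O(\eps^2/\delta^2)$. If $d>2\delta$, then $f_p-\log|\cdot-p|$ is constant near $x_k$, by \eqref{jensen}. Taylor's formula then bounds the error by $C\eps^3/d^3$, and these terms have bounded sum by separation. This proves \eqref{F}.

Obtain $Y$ from $\Phi X$ by moving $\Phi x_2$ to a point $y$ with $|y-p|=\eps n^{-s}$. Since $|\Phi x_2-x_2|=o(\eps)$, \eqref{F} applies at both $y$ and $\Phi x_2$. Hence
$$\calE(Y)=\calE(\Phi X)+2s\log n+O(1)\le c\log n$$
for large $n$. By Jensen's inequality, the product of the distances to any $n$ points has $L^2(\sigma)$-norm at least $e^{n\kappa}$. So \eqref{mu} and \eqref{F} give
$$\mu(Y)\ge\frac n2\cdot\frac{e^{n\kappa}}{|y-p|\,e^{F(p)}}=n^{1/2+\gamma/2+s+o(1)}.$$
If $c\le\frac12$, let $\gamma\uparrow\sqrt{2c}$ and $s\downarrow0$. If $c>\frac12$, take $\gamma=1$ and let $s\uparrow\frac c2-\frac14$. In both cases the exponent matches Step 2.
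\end{proof}

\section{Concluding remarks}\label{conc}

An estimate of the form \eqref{two} was proved in \cite{BEMO} for the points constructed there, using their explicit arrangement. See \cite{BL} for explicit constants in a related construction. Etayo \cite{E} proved a kind of converse to \eqref{SS}: optimally conditioned polynomials have zeros of small energy. Theorem \ref{t1} needs no information about the arrangement of a minimizer or the value of the minimal energy.

The separation of Fekete points on the sphere is classical \cite{RSZ}. Maximum principle arguments for Coulomb minimizers, in the spirit of Lemma \ref{temp}, go back to Lieb; see \cite{RS}.

The quantity $a_v[\nu,\nu]$ is the ``anisotropy'' or ``angle term'' of the planar Coulomb gas. The idea of controlling linear statistics by showing that this term is small is due to Lebl\'e and Serfaty \cite{LS} and to Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}. The closest relatives of Proposition \ref{stress} are Serfaty's quantitative mesoscopic estimates in the planar bulk \cite{Se}, which also cover minimizers. Summation of such estimates over scales was used in \cite{LLZ} to study the maximum of the potential at fixed temperature. Those works obtain smallness from expansions of the free energy or minimal energy. Our rotation argument replaces that step. It applies on the sphere to any tempered configuration with controlled gain, which is what Theorems \ref{t3} and \ref{t4} require. Local translations of subsystems are used for a different purpose in \cite{Le}.

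Some questions remain. We have not tried to compute the constant in Theorem \ref{t1}. We expect, but have not proved, that $\beta\gtrsim(\log n)^2$ is necessary for optimal conditioning of the gas. Finally, Theorem \ref{t3} describes what a solution of Smale's seventh problem would deliver, but does not provide one. See \cite{K} for recent work on the algorithmic question.

\end{document}
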